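\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\del}{\backslash}
\newcommand{\claim}[2]{\par\medskip\noindent(#1)\quad{\sl #2}\par\medskip}
\begin{document}

\centerline{\bf $K_t$ MINORS IN LARGE HIGHLY CONNECTED GRAPHS}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf ABSTRACT}
\medskip
\noindent
Norin and Thomas announced that every sufficiently large $t$-connected graph with no $K_t$ minor can be made planar by deleting $t-5$ vertices. Proofs have appeared only for $t\le7$. We prove the statement for every $t$ for graphs of sufficiently large tree-width. We also prove that every sufficiently large $(t+6)$-connected graph has a $K_t$ minor.

\section{Introduction}

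All graphs are finite and simple, and $\del$ denotes deletion. A graph is {\em $k$-apex} if it can be made planar by deleting at most $k$ vertices. J\o rgensen~\cite{Jor} conjectured that $6$-connected graphs with no $K_6$ minor are $1$-apex. Kawarabayashi, Norine, Thomas and Wollan~\cite{KNTW,KNTW2} proved this for all sufficiently large graphs. As reported in~\cite{KNTW}, Norin and Thomas announced the following extension. We state it as a conjecture because, to our knowledge, no proof has been published.

\begin{conjecture}\label{con}
For every $t\ge6$, every sufficiently large $t$-connected graph with no $K_t$ minor is $(t-5)$-apex.
\end{conjecture}

Erginsoy~\cite{Erg} recently settled the case $t=7$. For general $t$ the known results need much higher connectivity. B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BKMM} obtain a $K_t$ minor in large graphs of connectivity about $31t/2$, or about $3t$ under an additional condition on the minimum degree.

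The proofs for $t=6$ and $t=7$ divide according to tree-width, and~\cite{KNTW} treats the case of large tree-width. Our main result settles that case for all $t$.

\begin{theorem}\label{main}
For every $t\ge6$ there exists $w$ such that every $t$-connected graph of tree-width at least $w$ with no $K_t$ minor is $(t-5)$-apex.
\end{theorem}

With no assumption on tree-width we lose an additive constant.

\begin{theorem}\label{plus}
For every $t\ge6$ there exists $N$ such that every $(t+6)$-connected graph on at least $N$ vertices has a $K_t$ minor.
\end{theorem}

The join of $K_{t-5}$ with a $5$-connected planar graph is $t$-connected and has no $K_t$ minor. Thus Theorem~\ref{plus} determines the least sufficient connectivity to within five. We do not prove Conjecture~\ref{con} in full. For $t\ge8$ it remains open for graphs of bounded tree-width whose connectivity is between $t$ and $t+5$.

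Here is the plan. Section~\ref{sec:pass} studies linkages through a part of a graph. Section~\ref{sec:roots} treats graphs in which $t-4$, $t-5$ or $t-6$ vertices attach to a wall in many places. The last of these cases uses the society theorem of~\cite{KNTW}. In Section~\ref{sec:light} we combine these results with the excluded minor structure theorem and Euler's formula, and find a vortex with much positive curvature around it. In Section~\ref{sec:vortex} we follow this curvature inwards to the first layer at which the vortex is not planar. We show that at least half of the missing connectivity is carried by paths at or beyond that layer, and each such path supplies two branch sets. Section~\ref{sec:btw} proves Theorem~\ref{plus}.

Several ideas come from earlier work. Using Euler's formula to find many non-planar pieces of a vortex is from~\cite{KNTW}. Auxiliary graphs on linkages, and tokens sliding on them, are used in~\cite{KNTW2,FKMPW}. Lemmas~\ref{teeth} and~\ref{ladder} are relatives of the pinwheel theorems of~\cite{KNTW2,NT}. For $t=7$, an Euler count leading to pinwheels and a lemma on return paths appear in~\cite{Erg}.

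We fix $t\ge6$. A number is {\em bounded} if it is at most a function of $t$. There are {\em many} objects if their number can be made to exceed any bound we need, by choosing $w$ or $N$ large. Walls and their perimeters, corners and compasses, planar walls, and bridges are as in~\cite{KNTW}.

\section{Passages}\label{sec:pass}

A {\em society} is a graph $L$ with a cyclically ordered set $\Omega$ of vertices. It is {\em rural} if $L$ can be drawn in a disk with $\Omega$ on the boundary in order. A {\em cross} is a pair of disjoint paths whose ends alternate in $\Omega$ and which have no other vertex in $\Omega$. We use the two paths theorem in the following forms; see~\cite[Theorem~2.4]{GM9} and~\cite[Theorem~3.1]{KNTW}.

\begin{theorem}\label{2paths}
A society $(L,\Omega)$ with no cross can be made rural by repeatedly deleting a connected set disjoint from $\Omega$ with at most three neighbors, and making those neighbors pairwise adjacent. It is itself rural if, for every separation $(X,Y)$ of order at most three with $\Omega\subseteq X$, the graph $L[Y]$ can be drawn in a disk with $X\cap Y$ on the boundary.
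\end{theorem}

Two members of a family of disjoint paths are {\em joined} if some path has an end in each and is otherwise disjoint from the family.

\begin{lemma}\label{nocross}
Let $P_1,\dots,P_n$ be disjoint paths in $L$, where $P_i$ has ends $s_i,s_i'$ and only $P_1$ and $P_n$ may be trivial. Assume that

{\rm(i)} only consecutive paths are joined, and this stays true when any one $P_i$ is replaced by a path with the same ends disjoint from the others, and

{\rm(ii)} for no $i$ are there disjoint paths from $s_i$ to $s'_{i+1}$ and from $s_{i+1}$ to $s_i'$ avoiding all $P_j$ with $j\ne i,i+1$.

\noindent Then $L$ has no cross for the order $(s_1,\dots,s_n,s_n',\dots,s_1')$.
\end{lemma}

\begin{proof}
Choose a cross $Q,R$ with as few edges outside $\bigcup P_i$ as possible. Suppose that $P_i$ meets the cross and that one of its ends, say $s_i$, is not an end of the cross. Follow $P_i$ from $s_i$ to the first vertex $u$ of the cross, say $u\in V(Q)$. Let $a$ be the end of $Q$ on the same side of the ends of $R$ as $s_i$. Replacing $uQa$ by $uP_is_i$ gives another cross, and so $uQa=uP_is_i'$. Thus every $P_i$ that meets the cross either is {\em double}, meaning that it contains two ends of the cross, or meets just one of $Q,R$ and contains one of its ends.

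If no path is double, then $Q$ and $R$ show that two disjoint pairs of paths are joined. Both pairs are consecutive, and so the ends do not alternate. If two paths are double, then they are joined, and (ii) fails. So let $P_i$ be the only double path. If $s_i,s_i'$ are the ends of $Q$, then replacing $P_i$ by $Q$ contradicts (i), because of $R$. Otherwise the other ends of $Q$ and $R$ lie on different paths joined to $P_i$, that is, on $P_{i-1}$ and $P_{i+1}$. Again the ends do not alternate.
\end{proof}

A {\em passage} is a graph $J$ with disjoint paths $(P_i:i\in Q)$, where $P_i$ runs from $s_i$ to $s_i'$ and may be trivial. The elements of $Q$ are {\em labels}, the vertices $s_i,s_i'$ are {\em terminals}, and the other vertices form the {\em interior}. The passage is {\em $k$-connected} if every non-empty subset of the interior has at least $k$ neighbors.

A {\em linkage} is a set of $|Q|$ disjoint paths from $\{s_i\}$ to $\{s_i'\}$. Its {\em $i$-th path} is the one that starts at $s_i$. Each linkage induces a permutation of $Q$, and we let $\Pi$ be the group these generate. The {\em chart} of $J$ is the smallest $\Pi$-invariant graph $\Gamma$ on $Q$ in which $i,j$ are adjacent whenever the $i$-th and $j$-th paths of some linkage are joined.

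Let $J'$ be a subgraph of $J$ that meets each path of some linkage in a subpath or not at all. With these subpaths and their labels, $J'$ is a passage. We call it a {\em subpassage} if it contains all edges of $J$ incident with its interior. A subpassage inherits $k$-connectivity. Its linkages extend to linkages of $J$, so its chart is contained in $\Gamma$ and its group in $\Pi$.

Menger's theorem and submodularity give two ways of {\em cutting out} a subpassage with label set $Q$. If vertices $u,v$ of $P_i$ are used by all linkages, then $uP_iv$ is the $i$-th path of such a subpassage. If two edges of $P_i$ are used by all linkages, then the part of $P_i$ between them is the $i$-th path of such a subpassage, which contains all other edges incident with that part.

\begin{lemma}\label{push}
Let $J$ be a subpassage of a $5$-connected passage with chart $\Gamma$ and group $\Pi$, and let its label set $Q$ be connected in $\Gamma$. Let $\mu\in Q$ have either one neighbor in $Q$, or two that lie in different components of $\Gamma\del\mu$. Assume that $\Pi$ does not contain the transposition of $\mu$ and a neighbor. For a neighbor $\lambda\in Q$ of $\mu$ let $Q_\lambda$ be the component of $\Gamma[Q]\del\mu$ containing $\lambda$. Let $P$ be the $\mu$-th path of $J$.

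Then either, for some $\lambda$, there is a subpassage with label set $Q_\lambda$ whose $\lambda$-th path has an internal vertex, or there are a linkage containing $P$ and a connected subgraph $K\supseteq P$, disjoint from the other paths, with the following properties. Let $B_\lambda$ be the $\lambda$-th path, and let $e(y)$ be the number of neighbors of $y$ in $K$.

{\rm(a)} Every internal vertex $y$ of $B_\lambda$ has $e(y)\ge1$.

{\rm(b)} Every internal vertex of $B_\lambda$, and every edge of $B_\lambda$ between two such vertices, is the $\lambda$-th path of a subpassage with label set $Q_\lambda$. This subpassage contains all edges incident with that path, except those going to $K$ and two edges of $B_\lambda$.

{\rm(c)} Assume that all interior vertices of $J$ in $K$ have degree at least six. Let $\sigma=\sum(2-e(y))$, the sum taken over all internal vertices of the paths $B_\lambda$. If $\mu$ has one neighbor and $P$ is a single vertex of degree $d\ge3$, then $\sigma\ge d-2$. If $\mu$ has one neighbor and $P$ has an internal vertex, then $\sigma\ge2$. If $\mu$ has two neighbors, $P$ has an internal vertex and $J$ is $7$-connected, then $\sigma\ge1$.
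\end{lemma}

\begin{proof}
Choose the linkage so that the component $K$ of $J\del\bigcup V(B_\lambda)$ containing $P$ is maximal. By the definition of the chart, $K$ meets no other path, and no component of $J\del V(K)$ meets paths labeled in two different sets $Q_\lambda$. Let $J_\lambda$ be the union of the components that meet paths labeled in $Q_\lambda$. Let $y_0,\dots,y_l$ be the ends of $B_\lambda$ and its vertices with a neighbor in $K$, in order.

Every linkage of $J_\lambda$ has all the $y_j$ on its $\lambda$-th path. Indeed, its permutation fixes $\mu$, and hence $\lambda$. An internal $y_j$ is used by the maximality of $K$, and it lies on a path joined to $P$. If some linkage has a further vertex between $y_j$ and $y_{j+1}$, then cutting out that part of $J_\lambda$ gives the first outcome. So we may assume that $B_\lambda=y_0\dots y_l$ and that every linkage of $J_\lambda$ contains $B_\lambda$. This gives (a), and cutting gives (b).

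For (c) let $L$ be the subgraph induced on $K$ and the paths $B_\lambda$. By $5$-connectivity at least one $B_\lambda$ is non-trivial. For each non-trivial $B_\lambda$ add a vertex $w_\lambda$, adjacent to those internal vertices of $B_\lambda$ that have a neighbor outside $L$. Each such vertex is linked outside $L$ to another path labeled in $Q_\lambda$, for otherwise a component of $J\del V(L)$ would provide a detour for $B_\lambda$. Hence the assumptions on $\Gamma$ and $\Pi$ allow us to apply Lemma~\ref{nocross} to $w_\lambda,B_\lambda,P$, followed by $B_{\lambda'},w_{\lambda'}$ if there is a second neighbor $\lambda'$. So the corresponding society has no cross.

Let $X$ be a non-empty set of vertices not in its cyclic order. If $X$ has no neighbor $w_\lambda$, then it has at least five neighbors. Otherwise it has the neighbor $w_\lambda$, two neighbors on $B_\lambda$, and a neighbor in $K$, by (a) and the connectivity of $K$. By Theorem~\ref{2paths} the society is rural. As $K$ is connected and the paths $B_\lambda$ have no chords, $L$ can be drawn in a disk with these paths and the ends of $P$ on the boundary.

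Add edges to obtain a triangulated disk. By Euler's formula the sum of $4-\deg$ over the boundary and of $6-\deg$ over the other vertices is six. Therefore
\[
\sigma\ \ge\ 6-T+\sum(\deg v-6),
\]
where $T$ is the sum of $4-\deg$ over the terminals on the boundary, and $v$ ranges over the interior vertices of $J$ in $K$. In the first case $T\le 2+2+(4-d)$. If $P$ has an internal vertex, then each end of $P$ has degree at least three, and gains another neighbor for each adjacent end of a path $B_\lambda$ that has degree two. So $T\le4$ in the second case and $T\le6$ in the third. In the third case the last sum is positive.
\end{proof}

We build minors by playing a game. Let $J_1,J_2,\dots$ be disjoint passages in a graph, with the same labels, the same chart $\Gamma$ and the same set of induced permutations. Assume that their paths occur in this order as subpaths of disjoint paths $(P_i:i\in Q)$, which meet the passages nowhere else. Every element of $\Pi$ can be realized by relinking a number of consecutive passages that depends only on $|Q|$. So for each edge $ij$ of $\Gamma$ we can relink a few consecutive passages, with the identity as total permutation, so that the $i$-th and $j$-th paths are joined.

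Now place {\em tokens} on distinct vertices of $\Gamma$, and let them travel along the corresponding paths. We may create a token on an empty label, remove a token, or slide a token along an edge of $\Gamma$ to an empty label. We may let two tokens on adjacent labels {\em touch}, and we may {\em hand over} a label from one token to a new one. Given enough passages, any such sequence of moves can be carried out in the graph. The tokens trace disjoint connected subgraphs, and two of these are adjacent if the tokens touch or one hands over to the other.

\section{Walls with roots}\label{sec:roots}

Until the end of Section~\ref{sec:vortex}, $G$ is a $t$-connected graph that has no $K_t$ minor and is not $(t-5)$-apex. For $A\subseteq V(G)$, a {\em root} is a connected subgraph of $G\del A$ adjacent to every vertex of $A$. The following cannot occur:

\claim{$*$}{$G\del A$ has a $K_{t-|A|}$ minor in which every branch set includes a root, and there are $\binom t2$ further disjoint roots disjoint from the branch sets.}

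\noindent Indeed, the further roots can be used to make $A$ a clique.

A subwall is {\em crossed} in a graph $H$ if two disjoint paths of $H$ join its opposite corners and are otherwise disjoint from it. The next lemma is essentially folklore.

\begin{lemma}\label{crossed}
Let $W$ be a wall in a $4$-connected non-planar graph $H$. Let $W_1,\dots,W_k$ be subwalls at least $50$ layers away from each other and from the perimeter of $W$. Then all but at most two of them are crossed.
\end{lemma}

\begin{proof}
Let $W_i^+$ be $W_i$ with ten more layers. Suppose that a path with no edge or internal vertex in $W$ joins a vertex of some $W_i^+$ to a vertex of $W$ not on a common brick with it. Then routing through $W$ shows that every $W_j$ more than $20$ layers away from both ends is crossed. So we may assume that there is no such path. Let $L_i$ consist of $W_i^+$ and the $W$-bridges attached strictly inside its perimeter. If $L_i$ has disjoint paths joining the opposite corners of $W_i^+$, then every other $W_j$ is crossed. So we may assume not.

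Apply Theorem~\ref{2paths} to $L_i$ and these four corners. By $4$-connectivity each deleted set meets the perimeter of $W_i^+$. Having at most three neighbors, it stays within three layers of it. Let $D$ be the fifth cycle around $W_i$, and let $B$ be the $D$-bridge containing $W_i$. It follows that $B\cup D$ is planar.

Suppose that $W_i$ is not crossed. Delete from $H$ the vertices of $W_i$ other than its corners, and apply Theorem~\ref{2paths} again. Now each deleted set has a neighbor in $W_i$, and stays within three layers of $W_i$. Hence contracting $B\del V(D)$ to a vertex makes $H$ planar. This contraction does not change which $D$-bridges overlap. As $B\cup D$ is planar, so is $H$, a contradiction.
\end{proof}

Choose one vertex of degree two on the top row of each top brick of a wall $W$ in $G\del A$, and call these vertices {\em pegs}. We use three kinds of {\em gadgets}, each meeting $W$ only in pegs.
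\begin{itemize}
\item A {\em tooth} is a root disjoint from $W$ with an edge to one peg.
\item A {\em rung} is a root disjoint from $W$ with edges to two pegs.
\item An {\em arch} consists of a path between two pegs, and a tooth disjoint from that path. The root of the tooth is adjacent to the interior of the path, and its peg lies between the ends of the path.
\end{itemize}

Suppose that disjoint gadgets are given. Let $W'$ be a subwall whose height and distance from the perimeter are large compared with their number. Extend the gadgets through $W$ to pegs of $W'$, keeping the order. Then reduce $W'$ by contraction and deletion to a {\em cylinder}. This consists of concentric cycles $D_1,\dots,D_5$, with the pegs used and the corners on $D_1$, and a radial column starting at each of them.

If $W'$ is crossed, then there is a cross with its ends among those vertices, otherwise disjoint from the cylinder, that {\em meets at most four gadgets}. To see this, choose the cross with as few edges outside the gadgets as possible. If it met a gadget containing none of its ends, we could follow that gadget from a peg and reroute as in Lemma~\ref{nocross}, saving an edge.

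In the next three lemmas $n_0$ and $h_0$ are sufficiently large numbers depending only on $t$.

\begin{lemma}\label{teeth}
If $|A|=t-4$, then no wall of height at least $h_0$ in $G\del A$ has $n_0$ disjoint teeth.
\end{lemma}

\begin{proof}
The graph $H=G\del A$ is $4$-connected. Suppose first that it is not planar. We obtain a cylinder with a cross disjoint from most of the teeth. Let $r_1,r_2,r_3,r_4,a,b,c,d$ occur on $D_1$ in this order, where the $r_i$ are pegs of teeth and the cross joins $a$ to $c$ and $b$ to $d$. We define four branch sets, the $i$-th containing the tooth at $r_i$.

The fourth runs along $D_1$ from $r_4$ through $a$, and stops just before $b$. The third runs by way of $D_2$ to the column of $b$, and stops just before $b$. The second runs by way of $D_3$ to $c$, and along the cross to just before $a$. The first runs by way of $D_4$ to $d$, and along the cross to $b$. Together with the segments of $D_1$ between the $r_i$, these give a $K_4$ minor as in $(*)$.

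So $H$ is planar. For each $\alpha\in A$ the graph $G[V(H)\cup\{\alpha\}]$ is not planar, because $G$ is not $(t-5)$-apex. By Lemma~\ref{crossed} some subwall is crossed in all these graphs. So we have one cylinder, and for each $\alpha$ a cross $P_\alpha,Q_\alpha$ that meets at most four teeth. This cross must use $\alpha$, say on $P_\alpha$. Let $I$ be an interval of $D_1$ that contains no end of these crosses, and contains the pegs of at least $\binom t2+3$ teeth disjoint from all of them.

Draw $H$ in the plane with the cylinder inside $D_1$. Every $Q_\alpha$ lies outside $D_1$. Let the cycle $C$ bound the face of $D_1\cup\bigcup_\alpha Q_\alpha$ that lies outside $D_1$ and is incident with $I$. One end of $P_\alpha$ is separated from $I$ on $D_1$ by the ends of $Q_\alpha$. The component of $P_\alpha\del\alpha$ containing that end is disjoint from $C$. These components, together with the cylinder minus $D_1$, form a root. Divide $C$ into three arcs, each containing the peg of one of our teeth. The arcs with their teeth, and the new root, give $(*)$.
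\end{proof}

\begin{lemma}\label{ladder}
If $|A|=t-5$, then no wall of height at least $h_0$ in $G\del A$ has $n_0$ disjoint arches that span disjoint intervals of the top row, or $n_0$ disjoint rungs whose left pegs all precede their right pegs.
\end{lemma}

\begin{proof}
The graph $G\del A$ is $5$-connected and not planar, so we obtain a cylinder with a cross. It suffices to find a cycle with vertices $p_1,\dots,p_n,q_1,\dots,q_n$ in this order, where $n=\binom t2+5$, and disjoint roots off the cycle, the $i$-th adjacent to $p_i$ and $q_i$. For then we divide the cycle into five arcs containing
\[
\{p_1,p_2\},\quad\{p_3,p_4\},\quad\{p_5,q_1\},\quad\{q_2,q_3\},\quad\{q_4,q_5\},
\]
and add to them the roots numbered $1,3,5,2,4$, respectively. This gives $(*)$.

In the case of arches, take $n$ of them between two consecutive ends of the cross. Follow $D_1$, detouring along the paths of the arches, and extend their roots down the columns to $D_2$. This gives a ladder with one rail on $D_1$ and one on $D_2$. Going round the cylinder, we use the cross to exchange the two rails, and obtain the required cycle.

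In the case of rungs, take $n$ of them whose left and right pegs lie in intervals $I_1,I_2$ of $D_1$ containing no end of the cross. By the Erd\H os--Szekeres theorem we may assume that their orders on $I_1$ and $I_2$ are equal or opposite. Write $I_1=p_1\dots p_n$ and $I_2=q_1\dots q_n$. If the orders are equal, then $D_1$ is the required cycle. Otherwise we need disjoint paths from $p_n$ to $q_1$ and from $q_n$ to $p_1$.

If a path of the cross has an end in each of the two gaps between $I_1$ and $I_2$, use it for the first connection, and use $D_2$ for the second. Otherwise we may assume that $p_n,a,b,c,d,q_n$ occur in this order, where the cross joins $a$ to $c$ and $b$ to $d$. Go from $p_n$ to $a$, across to $c$, and along $D_2$ under $I_2$ to $q_1$. Go from $q_n$ to $d$, across to $b$, and along $D_2$ under $I_1$ to $p_1$.
\end{proof}

For the third lemma we need three known results. The first is due to Marx, Seymour and Wollan~\cite[2.1]{MSW}, and the second to DeVos and Seymour~\cite{DS}; see~\cite[Theorem~2.5]{KNTW}.

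\begin{theorem}\label{rootedgrid}
Let $g\ge k$ and $n>k(g+2k)$. Let a graph have an $n\times n$ grid minor and a set $S$ of $k$ vertices. Assume that no separation of order less than $k$ has $S$ on one side and a row of the grid on the other. Then some $g\times g$ subgrid, disjoint from $S$, is linked to $S$ by $k$ disjoint paths that end in different branch sets along one of its sides and are otherwise disjoint from it.
\end{theorem}

\begin{theorem}\label{ds}
If $(L,\Omega)$ is rural and every vertex outside $\Omega$ has degree at least six, then $|V(L)|\le|\Omega|^2/12+|\Omega|/2+1$.
\end{theorem}

The third is the core of~\cite{KNTW}. It combines Theorems~1.7, 1.8 and~10.3 of that paper with the constructions that prove its Theorems~11.1 and~11.2. The forest $F$ comes from a turtle, three crossed paths, a gridlet or a separated doublecross. The two other outcomes of Theorem~1.8 would make $H$ either $1$-apex or of minimum degree less than six.

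\begin{theorem}\label{society}
Let $s$ be sufficiently large. Let $H$ be a $6$-connected graph that is not $1$-apex, with a planar wall of height sufficiently large in terms of $s$. Then $H=H_0\cup H_1$, where $H_1$ is drawn in a disk with $V(H_0\cap H_1)$ on the boundary, and the following hold.

The graph $H_1$ includes a large central subwall $W'$, and $s$ disjoint cycles separating $W'$ from the boundary. There is a forest $F$ in $H$ with at most twelve leaves, and at most six in each component. The graph $F\cap H_1$ consists of disjoint paths, the {\em legs}, that run from the boundary to the leaves and meet each of the cycles in a path. The union of $F$ with the cycles has a $K_6$ minor, and this remains true if the legs and cycles are replaced by any others with these intersections and the same starting vertices.
\end{theorem}

\begin{lemma}\label{flat}
If $|A|=t-6$, then $G\del A$ has no planar wall of height at least $h_0$ such that every vertex of its compass is adjacent to all of $A$.
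\end{lemma}

\begin{proof}
Apply Theorem~\ref{society} to $H=G\del A$, with $s\ge12$. Let $S$ be the set of starting vertices of the legs. Suppose that a separation of $H_1$ of order less than $|S|$ separates $S$ from a row of $W'$. Its separator misses a leg and one of the cycles, say $C$. So $C$ lies strictly on the side of $S$, and most of $W'$ lies strictly on the other side. Delete the separator and let $U$ be the component containing $C$. The at most eleven neighbors of $U$ lie on a common face of the component of $H_1\del V(U)$ that contains most of $W'$. All other vertices of that component are inside $C$, and have degree at least six in it. This contradicts Theorem~\ref{ds}.

By Theorem~\ref{rootedgrid} we may therefore choose new legs and cycles so that the cycles lie in $W'$, and each leg enters $W'$ before it reaches them. We may leave $\binom t2$ vertices of $W'$ unused. Every vertex of $W'$ is a root. Take a $K_6$ minor in the union of the new forest and the cycles.

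A branch set $X$ that includes no vertex of $W'$ is a subtree of a component $T$ of the forest, and $T\del X$ has at least five components. Each of these contains a leaf of $T$, and so one of them is a path. Extend $X$ along this path to its first vertex in $W'$. This only shortens a pendant path of a branch set that meets one of the cycles. After doing this for each such $X$ we have $(*)$.
\end{proof}

\section{Finding light edges}\label{sec:light}

We use the structure theorem of Diestel, Kawarabayashi, M\"uller and Wollan~\cite[Theorem~2]{DKMW}. We state the parts we need.

\begin{theorem}\label{structure}
For every $\beta\ge3$ there exists $\alpha$ such that the following holds for every $r\ge\beta$. Every graph $G$ with no $K_t$ minor and sufficiently large tree-width has a set $Z$ of at most $\alpha$ vertices such that $G\del Z$ is the union of a graph drawn in a surface $\Sigma$ of bounded genus, at most $\alpha$ {\em vortices}, and some {\em flaps}. Each vortex or flap meets the rest only in its {\em society}, which lies on the boundary of a disk in a face. These disks have disjoint interiors, and the society of a flap has at most three vertices. Let $G_0$ be the drawn graph with the society of each flap made a clique, by adding {\em virtual} edges. Then:

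{\rm(i)} any one or two edges on the society of a flap can be realized by internally disjoint paths in the flap;

{\rm(ii)} $G_0$ has a wall $W$ of size $r$ drawn in a disk, and if $\Sigma$ is not the sphere, then $G_0$ has representativity at least $\beta$;

{\rm(iii)} each vortex is enclosed by disjoint cycles $C_1,\dots,C_\beta$ of $G_0$, listed from the inside, that bound nested disks; the disks of different vortices are disjoint from each other and from the disk of $W$;

{\rm(iv)} a vortex with society $w_1,\dots,w_n$ has a path-decomposition $(X_1,\dots,X_n)$ in which $X_j\cap X_{j+1}=Z_j\cup\{w_j\}$, the sets $Z_j$ avoid the society, and they all have the same size $p\le\alpha$. There are $p$ disjoint paths in the vortex that avoid the society and meet every $Z_j$ once. A further path, disjoint from these, runs in the vortex and the flaps through $w_1,\dots,w_n$ in order.
\end{theorem}

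We apply this with $\beta$ large compared with $t$ and $h_0$. Thus $\alpha$ is bounded, and we choose $r$ last. By drawing some edges in $\Sigma$, we may assume that every society vertex of a flap has a neighbor in the flap outside the society. By choosing $C_1,C_2,\dots$ in turn with minimal disks, we may assume that the face on the inner side of each edge of $C_i$ meets $C_{i-1}$, or meets the society if $i=1$. By (i), paths and walls of $G_0$ can be realized in $G$, and we do this without comment.

The wall $W$ defines a tangle in $G\del Z$ whose order grows with $r$. The {\em small side} of a separation of low order is the side that includes no row of $W$. The {\em rank} $\rho(X)$ of a set $X$ is the least order of a separation with $X$ in its small side, truncated at the order of the tangle. This is the rank function of a matroid~\cite[(12.1)]{GM10}. A closed set $F$ of bounded rank is itself the small side of a separation of order $\rho(F)$. Its separator $\partial F$ consists of the vertices of $F$ with a neighbor outside $F\cup Z$, and it spans $F$.

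\begin{lemma}\label{skew}
Let $\mathcal D$ be a family of pairs $(v,D)$ with $v\in D$ and $\rho(D)\le16$. Let $F_0$ be a closed set of bounded rank, and let $f$ be a function depending only on $t$. Then either the set of all the vertices $v$ has bounded rank, or there are a closed set $F\supseteq F_0$ of bounded rank and $f(\rho(F))$ members $(v_i,D_i)$ with $v_i\notin F$, such that the closures $F_i$ of $F\cup D_i$ satisfy the following.

The sets $L_i=F_i-F$ are disjoint, and $\partial F_i=\partial F\cup S_i$ with $S_i\subseteq L_i$. There is a wall of height at least $h_0$ outside $Z\cup\bigcup F_i$, and the vertices of $\bigcup S_i$ are linked to its pegs by disjoint paths with no other vertex in $Z\cup\bigcup F_i$.
\end{lemma}

\begin{proof}
Start with $F=F_0$ and $j=16$. We maintain the condition that $\rho(F\cup D)\le\rho(F)+j$ for all members with $v\notin F$. Among those members look for $N=f(\rho(F))+\rho(F)$ that together raise the rank of $F$ by $Nj$. If there are none, take a maximal list with the corresponding property, replace $F$ by the closure of its union with that list, and decrease $j$. If we reach $j=0$, then $F$ contains all the vertices $v$.

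Otherwise we find $N$ members, and by submodularity the sets $L_i$ are disjoint. A vertex of $\partial F$ has a neighbor outside $F\cup Z$, so it fails to be in $\partial F_i$ for at most one $i$. Discard those indices. Then $|S_i|=j$, and $\partial F\cup\bigcup S_i$ is independent. Apply Theorem~\ref{rootedgrid} to this set and $W$, with $g$ sufficiently large.
\end{proof}

In the second outcome let $R_i$ be the component of $G[L_i]$ containing $v_i$. It meets $S_i$, for otherwise it would lie in the closed set $F$. We take $f$ large enough to apply the pigeonhole principle to subsets of $Z\cup\partial F$. By Lemma~\ref{teeth} we may then assume that

\claim{$**$}{no $R_i$ has $t-4$ neighbors in $Z\cup\partial F$.}

A vertex is {\em weak} if it lies strictly on the small side of a separation of $G\del Z$ of order at most four. Vertices of degree at most four in $G\del Z$ are weak, and so are the vertices of flaps outside their societies.

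\begin{lemma}\label{weak}
Some closed set $F_0$ of bounded rank contains all weak vertices and all their neighbors in $G\del Z$.
\end{lemma}

\begin{proof}
For a weak vertex $v$, let $D$ consist of $v$ and the corresponding separator. In the second outcome of Lemma~\ref{skew}, delete this separator and $\partial F$ from $G\del Z$. The component containing $v_i$ is included in $R_i$. It has at least $t$ neighbors in $G$, contrary to $(**)$. So the closure of the set of weak vertices has bounded rank. Now add the separators of the weak vertices on its boundary, and take the closure again.
\end{proof}

Note that an edge of $G_0$ with an end outside $F_0$ is not virtual. A vertex of $G_0$ is {\em sharp} if it lies outside the closed disks bounded by the cycles $C_1$, has degree five, and its five facial walks have length at most five.

\begin{lemma}\label{sharp}
The set of sharp vertices has bounded rank.
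\end{lemma}

\begin{proof}
For sharp $v$ let $D$ be the vertex set of its facial walks, and suppose that the second outcome of Lemma~\ref{skew} holds. Then $v_i$ has five neighbors in $G\del Z$, and so at least $t-5$ in $Z$. If $D_i$ met $F$, then $R_i$ would also have a neighbor in $\partial F$, contrary to $(**)$. So $D_i\subseteq L_i$. If $|S_i|\le4$, then the component of $G[L_i-S_i]$ containing $v_i$ contradicts $(**)$. So $|S_i|\ge5$. By the definition of rank there are five disjoint paths from $D_i-\{v_i\}$ to $S_i$ in $G[L_i]$, meeting $D_i$ only at their first vertices. Extend them to pegs.

The five facial walks with $v_i$ removed form a cycle $C$. For otherwise some closed curve meets $G_0$ only in $v_i$ and at most one other vertex, and passes between vertices of $D_i$. By Theorem~\ref{structure}(ii) it separates $\Sigma$, and so $D_i$ contains a weak vertex, a contradiction.

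We may assume that the $v_i$ have $t-5$ common neighbors. The five pegs belonging to $v_i$ span an interval of the top row. If many of these intervals have a common point, we obtain rungs that contradict Lemma~\ref{ladder}. So many of them are disjoint.

The starting vertices of the first and the last of the five paths divide $C$ into two open arcs. One of these arcs contains both a neighbor of $v_i$ and the start of one of the three middle paths. This is clear if both arcs contain such a start. Otherwise it holds because any three consecutive vertices of $C$ include a neighbor of $v_i$. This arc, with $v_i$ and that middle path, is a tooth. The other arc and the two outer paths complete an arch. This contradicts Lemma~\ref{ladder}.
\end{proof}

For a vertex $y$ of a cycle $C_1$, let $o(y)$ be the number of edges of $G_0$ at $y$ outside the closed disk bounded by $C_1$. An edge $yy'$ of $C_1$ is {\em light} if $o(y)+o(y')\le3$.

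\begin{lemma}\label{light}
The rank of the set of ends of light edges exceeds any prescribed bound if $r$ is sufficiently large.
\end{lemma}

\begin{proof}
Suppose not. Let $F\supseteq F_0$ be a closed set of bounded rank that contains all sharp vertices and all ends of light edges, and let $Y=\partial F$. Delete from $G_0$ the set $F-Y$ and everything in the open disks bounded by the cycles $C_1$. Let $G_1$ be the component containing most of $W$.

\claim{1}{Only boundedly many vertices of $G_1$ outside $F$ and the cycles $C_1$ have degree at least seven.}

Give each vertex of $G_1$ charge $6-\deg$, and each facial walk of length $\ell$ charge $6-2\ell$. The total is at least $6\chi(\Sigma)$. Outside $F$ the cycles $C_1$ fall into boundedly many arcs. Call the facial walks along their inner sides {\em special}. Move the charge as follows.
\begin{itemize}
\item A special walk takes $2$ from each occurrence of a vertex on it.
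\item Any other walk of length at least six takes $1$ from each occurrence.
\item Any other walk of length four or five that meets $Y$ takes $1$ from each occurrence that is neither in $Y$ nor next to a vertex of $Y$.
\item Each vertex of $Y$ takes $1$ from each neighbor.
\end{itemize}
Special walks and vertices of $Y$ end with charge at most six, and other walks with charge at most zero. A vertex $y\notin F$ on a cycle $C_1$ ends with at most $2-o(y)$. As no light edge has an end outside $F$, each arc contributes at most two.

Every other vertex has degree at least five. If it has degree five and gives nothing away, then its facial walks are not special, have length at most five and avoid $Y$. They are then facial walks of $G_0$, and the vertex is sharp, which is impossible. So all these vertices end with charge at most zero, and those of degree at least seven with at most $-1$. This proves (1).

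\medskip
Take many disjoint subwalls of height $2h_0$, side by side in the upper half of $W$. All but boundedly many of them lie in $G_1\del F$, and their disks contain no vertex of $Y$ and no vertex counted in (1). For such a subwall, delete its perimeter from $G\del Z$, and let $U$ be the component containing the rest of the subwall. Then $U$ avoids $F$. Hence it is drawn in the disk, and its vertices have degree at most six in $G\del Z$.

If many of the graphs $U$ have at least $t-5$ neighbors in $Z$, then they and the perimeters around them give arches on the lower half of $W$, contrary to Lemma~\ref{ladder}. So some $U$ has a set $A$ of at most $t-6$ neighbors in $Z$. As $G$ has minimum degree at least $t$, we have $|A|=t-6$, and every vertex of $U$ is adjacent to all of $A$. A subwall inside $U$, with its perimeter rerouted along outer chords if necessary, now contradicts Lemma~\ref{flat}.
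\end{proof}

\section{Using a vortex}\label{sec:vortex}

\noindent{\bf Proof of Theorem~\ref{main}.}
By Lemma~\ref{light}, for some vortex the light edges with no end in $F_0$ have ends of arbitrarily large rank. Hence there are many disjoint paths in $G\del Z$ from ends of such edges to $C_\beta$. Stop each at its first vertex on $C_\beta$.

From every vertex of $C_\beta$ draw a curve inwards that meets $G_0$ once in each $C_i$ and ends at a society vertex $w_j$. We can do this so that no two curves cross. Add $Z_j$ to such a curve, where $Z_n$ means $Z_{n-1}$, and call the result a {\em spoke}. A spoke has a bounded number of vertices, and any two spokes separate the part of $G\del Z$ within $C_\beta$. Each of our paths meets an interval of spokes, and each spoke meets boundedly many of the paths. So many of the paths lie in disjoint sectors between spokes. Each contains, for every $i<\beta$, a {\em tie}, that is, a path from $C_i$ to $C_{i+1}$ in the annulus between them.

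We use some sectors for their light edges and others for their ties, so that many sets of ties lie between any two chosen edges. In particular, the cycles $C_2,\dots,C_\beta$ and the ties include a wall of height at least $h_0$, with pegs on $C_2$ at the ends of ties from $C_1$.

Let $e=yy'$ be a chosen edge. From the midpoints of $e$ and of the two adjacent edges of $C_1$, draw non-crossing curves through the inner faces to the society. Complete them by the corresponding sets $Z_j$. After discarding boundedly many edges $e$, the part of $G\del Z$ between the first and the third curve is a passage $J_e$. Its paths are $e$, which we label $\lambda_0$, and subpaths of the $p+1$ paths of Theorem~\ref{structure}(iv). The middle curve shows that every linkage uses $e$. It also divides $J_e$ into two subpassages whose $\lambda_0$-th paths are $y$ and $y'$.

By passing to a subfamily we may assume that each of the $p+1$ paths either meets all the $J_e$ in the same single vertex, or meets them in disjoint subpaths. Add the vertices of the first kind to $Z$, and replace $J_e$ by the component of $J_e\del Z$ containing $e$. The passages are now disjoint. We may assume that they have the same labels, the same connected chart $\Gamma$, the same induced permutations, and the same set $A$ of neighbors in $Z$. Each of them is a root. Extending them along $C_1$ and ties gives teeth, and so by Lemma~\ref{teeth}
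\[
d:=t-|A|\ge5.
\]
Each $J_e$ is $d$-connected. As $e$ is light, at least $2d-7$ edges join $y$ and $y'$ to the rest of $J_e$. Also, one of $y,y'$ has all but at most three of its neighbors outside $A$ in its own subpassage.

Let $\lambda_0,\lambda_1,\dots,\lambda_k$ be the longest path in $\Gamma$ such that, for $i<k$, the label $\lambda_i$ has no neighbor other than $\lambda_{i-1}$ and $\lambda_{i+1}$. The group $\Pi$ fixes $\lambda_0$, and hence every $\lambda_i$. An {\em $i$-passage} is a subpassage of $J_e$ that has all the labels except $\lambda_0,\dots,\lambda_{i-1}$. It is {\em long} if its $\lambda_i$-th path has an internal vertex. It has {\em fan} $f$ if that path is a single vertex with at least $f$ neighbors in it. For $i<k$ we may apply Lemma~\ref{push} to an $i$-passage with $\mu=\lambda_i$.

\claim{1}{$\Gamma$ is not the path $\lambda_0\dots\lambda_k$.}

Suppose that it is. If $k\ge1$, then for a linkage of $J_e$ let $R$ be the component containing $e$ after the $\lambda_k$-th path is deleted. It contains all the other paths. Suppose first that, for many $e$, some such $R$ has a vertex of degree at most five in $G\del A$. Then $|A|=t-5$ and $R$ is a root. Start a token on $C_2$, and slide it along a tie and through earlier passages to $\lambda_k$. Let it follow the $\lambda_k$-th path past $R$, and bring it back in the same way. Before it returns to $C_1$, extend $R$ along $C_1$ and a tie to $C_2$. This is an arch, and the arches contradict Lemma~\ref{ladder}.

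So we may choose $e$ such that all vertices of all the graphs $R$ have degree at least six in $G\del A$. We claim that for each $i<k$ there is an $i$-passage that is long or has fan three. This holds for $i=0$. Given such an $i$-passage, Lemma~\ref{push} gives either a long $(i+1)$-passage or $\sigma\ge1$. In the latter case some vertex has $e(\cdot)=1$, and by (b) all but three of its neighbors lie in an $(i+1)$-passage. This proves the claim.

The last step, or the lightness of $e$ if $k=0$, gives a $k$-passage that is long or has fan $d-3\ge2$. It has only one path and a non-empty interior, contrary to $5$-connectivity. This proves (1).

\medskip
Let $b=\lambda_k$, let $I$ be the set of labels other than $\lambda_0,\dots,\lambda_k$, and let $m=|I|+1$. By (1) the label $b$ has at least two neighbors in $I$, and so $m\ge3$.

\claim{2}{$d\le2m$.}

We may assume that $d\ge7$. As in (1), for each $i<k$ there is an $i$-passage that is long or has fan four. If $k\ge1$, then applying Lemma~\ref{push} to the last of these gives a long $k$-passage, or $\sigma\ge2$. Every term of $\sigma$ is at most one. So in the latter case two consecutive vertices of $B_b$ have at most three edges to $K$ in total.

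Thus some $k$-passage $J$ either is long, or its $b$-th path is an edge whose ends have at least $2d-7$ edges to the rest of $J$. For $k=0$ we take $J=J_e$. If $J$ has a non-empty interior, then $d\le2m$, because $J$ has at most $2m$ terminals. Otherwise each of its other $m-1$ paths has at most two vertices. Such a path receives at most three of those edges, since four would allow a linkage that moves $b$. Hence $2d-7\le3(m-1)$, and so $d\le2m$ because $m\ge3$. This proves (2).

\medskip
We now play the token game on $\Gamma$, extended at $\lambda_0$ by a path whose vertices stand for $C_2,\dots,C_\beta$ and whose edges stand for the ties. Let $n=\min(m,t)$. Up to $n$ tokens rest on $C_2,\dots,C_{n+1}$, and we rank them from the inside.

\claim{3}{The tokens of rank at most $m-1$ can be permuted arbitrarily.}

Let $c_1,c_2\in I$ be neighbors of $b$. To exchange ranks $i$ and $i+1\le m-1$, slide the first $i-1$ tokens to labels of $I-\{c_1,c_2\}$, filling the labels furthest from $b$ first. Slide the next two tokens to $c_1$ and $c_2$, and bring them back in the other order. Then return the first $i-1$. This proves (3).

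\medskip
By (3), any two of $n$ tokens can be given consecutive ranks, and so can touch. Any of the first $n-1$ can be given rank one. It can then absorb an unused passage $J_e$, which is a root, by way of a tie and a piece of $C_1$.

Play $2n$ rounds, numbered modulo $2n$, with tokens $X_1,\dots,X_{2n}$. For $1\le j\le n$, rank $j$ is held by $X_j$ in rounds $j,\dots,j+n-1$ and by $X_{j+n}$ in the other rounds, with hand-overs in between. In each round all pairs of tokens present touch, the first $n-1$ absorb roots, and the order is restored. At the end we close up along the unused parts of the cycles. Two tokens of different ranks share a round, and two of the same rank hand over to each other. So we have a $K_{2n}$ minor.

Only $X_n$ and $X_{2n}$ lack roots. Replace the hand-overs at the start of rounds $1$ and $n+2$ by pauses, in which the old token has been removed and the new one not yet created. Ranks $1$ and $2$ each keep one hand-over. In a pause only $n-1$ tokens are present, so each of them can absorb a root. The token $X_{2n}$ is present in the first pause and $X_n$ in the second. We have $2n\ge t-|A|$ by (2), and many passages remain unused. This gives $(*)$, a contradiction.\qed

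\section{Graphs of bounded tree-width}\label{sec:btw}

We need a special case of a theorem of Kornhauser, Miller and Spirakis~\cite{KMS}; see~\cite[Theorem~B]{NS} for its formulation in terms of isthmuses.

\begin{theorem}\label{pebble}
Let a connected graph not be a cycle and have no cut-vertex of degree two. If at least three vertices are empty, then every placement of labeled tokens can be reached from every other by slides.
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{plus}.}
Suppose that $G$ is a large $(t+6)$-connected graph with no $K_t$ minor. It is not $(t-5)$-apex, and so by Theorem~\ref{main} it has bounded tree-width. No $t$ vertices are each adjacent to each of $t$ disjoint connected subgraphs avoiding them, because $K_{t,t}$ has a $K_t$ minor. In particular, deleting a bounded set leaves boundedly many components. Hence a tree-decomposition of bounded width, with no bag included in another, has a long path.

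This gives many nested separations of bounded order, with a vertex strictly between each two. We may assume that they have the same order $q$ and are linked by $q$ disjoint paths. For otherwise we can pass to a long such sequence of smaller order. We may also assume that each path meets the separators either always in the same vertex or in pairwise different vertices. Let $Z$ be the set of vertices of the first kind.

The part of $G\del Z$ between two of the separators is a passage, which we call a {\em window}. A label {\em sees} $\alpha\in Z$ if, for some linkage, a path from $\alpha$ through the window ends on the path with that label and otherwise avoids the linkage. By Ramsey's theorem we may assume that all windows have the same chart, the same induced permutations and the same relation of seeing. By the remark about $K_{t,t}$ we may assume that every component of a window has at most $t-1$ neighbors in $Z$. In particular, it contains one of the paths.

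Fix a component $\Gamma$ of the chart. From now on a window means its component with these labels. Windows are $7$-connected passages. Let $J_0$ be the longest one.

A {\em link} is a cut-vertex of $\Gamma$ of degree two. A {\em chunk} consists of a component of $\Gamma$ minus the links, together with its neighbors. The subgraph induced on a chunk has no cut-vertex of degree two, and it is a cycle only if $\Gamma$ is.

\claim{1}{There are a chunk $U$ and a set $A\subseteq Z$ such that every vertex of $A$ is seen by a label in $U$, and $2|U|+|A|\ge t+6$.}

Choose a subpassage $J$ of $J_0$ that has a non-empty interior and a connected label set, with as few labels as possible. It has at least four labels. Suppose first that the path of some link $\mu$ has an internal vertex. No automorphism of $\Gamma$ transposes a link with a neighbor and fixes everything else, so Lemma~\ref{push} applies. Its first outcome contradicts the choice of $J$. So $\sigma\ge1$, and some $y$ on a path $B_\lambda$ has $e(y)=1$.

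The subpassage that (b) gives for $y$ has an empty interior, by the choice of $J$. Hence $y$ has at most $2(\deg_\Gamma\lambda-1)+3$ neighbors outside $Z$. So $\lambda$ is not a link. We take for $U$ the chunk containing $\lambda$ and its neighbors, and for $A$ the set of neighbors of $y$ in $Z$.

Otherwise let $X$ be a component of the interior of $J$. The labels whose paths meet $X$ are not links and induce a connected subgraph of $\Gamma$. Every other label with a terminal adjacent to $X$ is adjacent to one of them. If no path meets $X$, then the labels with a terminal adjacent to $X$ form a clique of size at least four. In both cases these labels lie in one chunk $U$, and we let $A$ be the set of neighbors of $X$ in $Z$. This proves (1).

\medskip
Since $|A|\le t-1$, we have $|U|\ge4$.

\claim{2}{$\Gamma$ is not a cycle.}

Suppose that $\Gamma$ is a cycle, necessarily of length at least four. Making each of its two sets of terminals a clique turns $J_0$ into a $3$-connected graph. So by~\cite[Lemma~4.7]{KNTW} we may reroute the paths so that no bridge attaches to only one of them. Then every bridge attaches to exactly two consecutive paths.

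Let $R_i$ consist of $P_i$, $P_{i+1}$ and the bridges between them. Add a vertex $w$ adjacent to the attachments on $P_i$ of the bridges in $R_{i-1}$, and similarly a vertex $w'$ for $P_{i+1}$. The transposition of $i$ and $i+1$ is not an automorphism of $\Gamma$, and $\Gamma$ has no triangle. So Lemma~\ref{nocross} applies to $w,P_i,P_{i+1},w'$.

In this society, a connected set of non-terminals with at most three neighbors must be adjacent to $w$ or $w'$, say to $w$. Its other two neighbors then lie on $P_i$. As every bridge attaches to $P_{i+1}$, the set is a subpath of $P_i$. By Theorem~\ref{2paths}, $R_i$ can be drawn in a disk with $P_i$ and $P_{i+1}$ on the boundary. Hence $J_0$ is planar. But $J_0$ has many vertices, and all except its terminals have degree at least seven. This proves (2).

\medskip
Let $H$ be a long window with many windows on either side of it. Let $T$ and $T'$ be the sets of its left and right terminals with labels in $U$. Obtain $G^*$ from $G\del A$ as follows. Delete all edges of $H$ and all edges incident with its interior, except for the edges of those paths whose labels are not in $U$.

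\claim{3}{$G^*$ has $\min(|U|,\,t+6-|U|-|A|)$ disjoint paths from $T$ to $T'$.}

Suppose that a smaller set $Y$ separates $T$ from $T'$. Choose windows $F$ and $F'$ to the left and to the right of $H$, disjoint from $Y$. Since $|Y|<|U|$, they are linked in $G^*\del Y$ to $T$ and $T'$, respectively. So $Y$ separates $F$ from $F'$ in $G^*$. Therefore $Y$ contains every vertex of $Z-A$ seen by a label of $\Gamma$. For each label of $\Gamma$ outside $U$, it also contains a vertex of the corresponding path between $F$ and $F'$.

Remove the latter vertices from $Y$, and add $A$ and all left terminals of $H$. The resulting set has at most $|Y|+|U|+|A|<t+6$ vertices. It separates $F$ from $F'$ in $G$, because a minimal path between them avoiding it either stays in the window between them, and so meets a left terminal of $H$, or avoids that window and lies in $G^*\del Y$. This contradiction proves (3).

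\medskip
Let $d=t-|A|$, $n=\min(d,|U|-3)$ and $r=d-n$. By (1) we have $r\le n$, and by (3) there are $r$ disjoint {\em return paths} from $T'$ to $T$, with no other vertex in $T\cup T'$. We play the game in $H$, with $n$ tokens on $U$. When we relink, the return paths follow the new paths with labels outside $U$. By (2) and Theorem~\ref{pebble}, every placement of the tokens can be reached.

Start with tokens $X_1,\dots,X_r$ at the left ends of the return paths, and with $n-r$ further tokens. Hand over from $X_j$ to a new token $Y_j$ for $j=1,\dots,r$ in turn. Then hand over from $Y_j$ to $X_j$ for $j=1,\dots,r$ in turn. Finish with each $X_j$ at the right end of its return path, which connects its two parts. At the start and after each hand-over, let all tokens present touch each other. Also let each of them visit, for every $\alpha\in A$, a label that sees $\alpha$, and connect it to $\alpha$ there. We obtain a $K_{n+r}=K_d$ minor in $G\del A$ whose branch sets are all adjacent to all of $A$.

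It remains to make $A$ a clique. Replace the first hand-over by a pause, or, if $r=0$, insert a pause before the tokens are created. In the pause there is room for one more token. For each pair of vertices of $A$ create a token, connect it to both of them, and remove it. Thus $G$ has a $K_t$ minor, a contradiction.\qed

\end{document}
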